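\documentclass[reqno,11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\def\R{\mathbb R}
\def\C{\mathbb C}
\def\e{\varepsilon}
\def\jx{\langle x\rangle}
\def\jX{\langle X\rangle}
\def\jt{\langle t\rangle}
\def\tH{\widetilde H}
\def\cR{\mathcal R}
\def\cN{\mathcal N}

\title[Decay, instability and blow-up for cubic NLS]{Global decay, instability and blow-up of small solutions of cubic NLS with a potential in one dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}
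\keywords{Nonlinear Schr\"odinger equation, resonance, lifespan, blow-up}

\begin{document}

\begin{abstract}
We study small localized solutions of $i\partial_tu=-\partial_{xx}u+Vu+N(u)$, where $V$ has no bound states and $N$ is any cubic form in $(u,\bar u)$ whose coefficient of $|u|^2u$ is real. Earlier work points to $\exp(c/\e^2)$ as the critical time for data of size $\e$. We show that what happens at that time is decided by the zero-energy resonance.

If $V$ is generic, all small solutions decay like $t^{-1/2}$ and exhibit modified scattering. If $V$ is non-generic, with no symmetry assumed, the solution follows an explicit planar ODE. For an open dense set of nonlinearities, and all but finitely many phases of the zero mode, this ODE decides between global decay and growth of $t^{1/2}\|u\|_{L^\infty}$ from $\e$ to a fixed constant. Growth occurs even for defocusing Hamiltonian equations. For $N=u^3$ and every non-generic $V$, including $V=0$, arbitrarily small Schwartz data blow up in finite time, and we find the exact asymptotics of the logarithm of the shortest lifespan.
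\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}
This paper concerns the Cauchy problem
\begin{equation}\label{NLS}
i\partial_tu=Hu+N(u),\qquad u(0)=u_0,\qquad H:=-\partial_{xx}+V(x),
\end{equation}
for $t\ge0$ and $x\in\R$, with the general cubic nonlinearity
\[
N=\sum_{j\in\{\pm1,\pm3\}}\lambda_jN_j,\qquad N_3=u^3,\quad N_1=|u|^2u,\quad N_{-1}=|u|^2\bar u,\quad N_{-3}=\bar u^3 .
\]
The data belong to the space $\Sigma$ with norm $\|u\|_\Sigma=\|u\|_{H^1}+\|xu\|_{L^2}$. Throughout, we assume:
\begin{enumerate}[label=(H\arabic*)]
\item $V$ is real and $\jx^{5/2}V\in L^1(\R)$;
\item $H$ has no eigenvalues;
\item $\lambda_1\in\R$, while $\lambda_3,\lambda_{-1},\lambda_{-3}\in\C$ are arbitrary.
\end{enumerate}
The potential is called \emph{non-generic} if $H\varphi=0$ has a bounded nonzero solution, and \emph{generic} otherwise. In particular $V=0$ is non-generic. We ask whether small solutions keep the linear decay rate for all time.

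\subsection{Known facts}
The form domain of $H$ is the algebra $H^1$. Hence \eqref{NLS} is locally well posed in $H^1$ and in $\Sigma$, and a solution continues as long as it is bounded in $L^\infty$.

For $N=\pm|u|^2u$ and $V=0$, small solutions decay like $t^{-1/2}$ and scatter with a logarithmic phase correction \cite{HN98,KP,IT}. This was extended to generic potentials in \cite{N16,GPR,CP1}, and to non-generic potentials under parity assumptions in \cite{N18,CP2}. Without such assumptions, Polneau \cite{Po} obtained the linear decay rate up to time $\exp(c/\e^2)$, using a norm in which the weighted energy may grow like $t^{1/4}$.

The same time scale appears when gauge invariance is dropped. Murphy and Pusateri \cite{MP} reached it for every cubic $N$ and $V=0$, and showed that norms can grow afterwards when $\lambda_1$ is not real. For $V=0$, Hayashi and Naumkin \cite{HN08,HN15} constructed global solutions, with an additional logarithmic decay near $x=0$, under conditions on the coefficients and on the phase of $\int u_0$. Their analysis already contains the ODE for the zero Fourier mode used below; see also Remark \ref{rem:HN}. Small data blow-up is known for non-polynomial terms such as $|u|^p$ \cite{IW}, where the nonlinearity has a sign. We know of no such result under (H3).

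\subsection{Main results}
Let $\varphi$ be the solution of $H\varphi=0$ with $\varphi(-\infty)=1$; it is positive. We say that a solution with data of size $\e$ \emph{disperses} if it exists for all $t\ge0$, if
\begin{equation}\label{decay}
\|u(t)\|_{L^\infty}\lesssim\e\jt^{-1/2},
\end{equation}
and if there is $w\in L^2\cap L^\infty$ such that, for $t\ge1$,
\begin{equation}\label{scat}
\Big\|u(t,x)-t^{-1/2}e^{i\frac{x^2}{4t}-i\lambda_1|w(x/t)|^2\log t}\,w(x/t)\Big\|_{L^2_x}\lesssim\e t^{-1/4}.
\end{equation}

\begin{theorem}\label{thm:generic}
Let $V$ be generic. There is $\e_0>0$ such that every solution with $\|u_0\|_\Sigma\le\e\le\e_0$ disperses.
\end{theorem}

Now let $V$ be non-generic. Set $a:=\varphi(+\infty)>0$ and $\mu:=\frac{1+a^4}{1+a^2}$, and define the \emph{zero mode}
\begin{equation}\label{zeta}
\zeta[u]:=\frac{e^{-i\pi/4}}{\sqrt\pi\,(1+a^2)}\int_\R u\,\varphi\,dx .
\end{equation}
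In the time variable $\log t$, it will be governed by the equation
\begin{equation}\label{ODE}
\dot Z=\mu F(Z),\qquad F(Z):=-i\Big(\frac{\lambda_3}{\sqrt3}Z^3+\lambda_1|Z|^2Z-i\lambda_{-1}|Z|^2\bar Z-\frac{i\lambda_{-3}}{\sqrt3}\bar Z^3\Big).
\end{equation}

\begin{theorem}\label{thm:stable}
Let $V$ be non-generic, and suppose that $0$ is asymptotically stable for \eqref{ODE}. There is $\e_0>0$ such that every solution with $\|u_0\|_\Sigma\le\e\le\e_0$ disperses. Moreover,
\[
|u(t,x)|\lesssim\e t^{-1/2}(1+\e^2\log t)^{-1/2}\qquad\text{for }|x|\le\sqrt t,\ t\ge1 .
\]
\end{theorem}

To treat the other vector fields, write $F(\rho e^{i\theta})=\rho^3e^{i\theta}(f(\theta)+ig(\theta))$ with $f,g$ real. Then \eqref{ODE} reads $\dot\rho=\mu\rho^3f(\theta)$, $\dot\theta=\mu\rho^2g(\theta)$.

\begin{definition}\label{def}
Let $Z$ solve \eqref{ODE} with $Z(0)=\zeta_0\neq0$, on its maximal interval $[0,\tau_*)$. We define an index $\iota$ in two cases.
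\begin{enumerate}[label=(\alph*)]
\item If $g$ has no zero, $\iota:=\int_0^{2\pi}f/|g|\,d\theta$.
\item If $\arg Z(\tau)\to\theta_*$ as $\tau\to\tau_*$, where $g(\theta_*)=0$ and $g'(\theta_*)<0$, then $\iota:=f(\theta_*)$.
\end{enumerate}
We call $\zeta_0$ \emph{damped} if $\iota<0$ and \emph{amplified} if $\iota>0$.
\end{definition}

\begin{theorem}\label{thm:dich}
Let $V$ be non-generic and $u_0\in\Sigma$, and let $u$ be the solution with data $\e u_0$, where $\e>0$ is small depending on $u_0$.
\begin{enumerate}[label=(\roman*)]
\item If $\zeta[u_0]$ is damped, then $u$ disperses, and $|u(t,x)|\simeq(t\log t)^{-1/2}$ for $|x|\le\sqrt t$ and $\log t\ge\e^{-2}$. The implicit constants may depend on $u_0$.
\item If $\zeta[u_0]$ is amplified, then $\tau_*<\infty$, and there is a time $T_\e$ in the interval of existence such that
\[
\lim_{\e\to0}\e^2\log T_\e=\tau_*,\qquad |u(T_\e,0)|\ge c_0T_\e^{-1/2}.
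\]
Here $c_0>0$ depends only on $V$ and $N$.
\end{enumerate}
\end{theorem}

In case (ii) the bound \eqref{decay} fails. The next theorem shows that the solution may even cease to exist.

\begin{theorem}\label{thm:blow}
Let $V$ be non-generic and $N(u)=u^3$. Let $u_0\in\Sigma$ be nonnegative and nonzero. For $\nu\in\C$, let $T(\nu)\in(0,\infty]$ be the lifespan of the solution with data $\nu u_0$. Then
\begin{equation}\label{life}
\lim_{\e\to0}\ \e^2\log\inf_{|\nu|\le\e}T(\nu)=\tau_0:=\frac{\sqrt3\,\pi\,(1+a^2)^3}{2(1+a^4)}\Big(\int_\R u_0\varphi\,dx\Big)^{-2}.
\end{equation}
In particular, for $N=u^3$, all sufficiently small data in $\Sigma$ give global solutions if and only if $V$ is generic.
\end{theorem}

\begin{remark}[The dichotomy is typical]
Call $N$ \emph{nondegenerate} if either $g$ has no zero and $\int f/|g|\ne0$, or $g$ has zeros, all simple and none shared with $f$. In that case every $\zeta_0\neq0$ outside at most two lines through the origin is damped or amplified.

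Nondegeneracy is an open condition on the coefficients, and it is also dense. Indeed, changing $\lambda_1$ adds a constant to $g$ and leaves $f$ unchanged. Also, $\int f/|g|$ is real analytic on each of the two convex sets $\{\pm g>0\}$, and it is not identically zero there, by the next example.
\end{remark}

\begin{corollary}\label{cor:ham}
Let $V$ be non-generic, let $0<|\sigma|<1/4$ be real, and let
\[
N(u)=\pm\big(|u|^2u+\sigma(u^3+3|u|^2\bar u)\big).
\]
This equation is Hamiltonian, with energy $\int|u_x|^2+V|u|^2\pm(\frac12|u|^4+2\sigma|u|^2\operatorname{Re}u^2)$. With the focusing sign $-$, all small solutions disperse. With the defocusing sign $+$, the energy is positive, and yet Theorem \ref{thm:dich}(ii) applies to every $u_0$ with $\int u_0\varphi\ne0$.
\end{corollary}
\begin{proof}
For the sign $+$ we have $f=\sigma(3^{-1/2}\sin2\theta-3\cos2\theta)$ and $g=-1+g_1$, where $g_1=\sigma(3\sin2\theta-3^{-1/2}\cos2\theta)$ satisfies $|g_1|<1$. Since $f=\frac{3\sqrt3}{14}g_1+cg_1'$ for a constant $c$,
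\[
\iota=\frac{3\sqrt3}{14}\int_0^{2\pi}\frac{g_1}{1-g_1}=\frac{3\sqrt3}{14}\int_0^{2\pi}\frac{g_1^2}{1-g_1}>0 .
\]
The sign $-$ reverses the vector field. The origin is then a stable focus, and Theorem \ref{thm:stable} applies.
\end{proof}

\begin{remark}[Pure powers]\label{rem:HN}
For $N=u^3$, the zero mode is damped whenever $\int u_0\varphi\notin i\R$. For $N=|u|^2\bar u$ and $N=\bar u^3$ it is amplified outside finitely many rays. For instance, $N=\bar u^3$ gives $\dot Z=-\mu\bar Z^3/\sqrt3$, which conserves $\operatorname{Im}Z^4$, so the inward rays are repelling.

The case $N=\bar u^3$, $V=0$ is the subject of \cite{HN02}, where logarithmic decay is stated for phases near these rays. We have not re-examined the exact hypotheses of that paper. Theorem \ref{thm:dich}(ii) rules out \eqref{decay} for the data $\e u_0$ when the phase is fixed and not exactly on such a ray.
\end{remark}

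\subsection{Ideas of the proof}
\subsubsection{The vector field}
We factor $H=A^*A$ with $A=\varphi\,\partial_x\varphi^{-1}$, and we replace the Galilean field $x+2it\partial_x$ by $b(x)+2itA$ for a suitable $b$. Up to localized errors, the new field maps solutions for $H$ to solutions for $\tH=AA^*$. This avoids the nonlinear spectral distribution, and no continuity of the distorted Fourier transform at $k=0$ is needed. Such factorizations are a familiar tool in the stability theory of kinks; see for example \cite{LS}.

\subsubsection{Nonlinear estimates}
As in \cite{MP,Po}, the weighted norm can grow at the critical rate $t^{1/4}$. The main point is that the coefficient of $t^{1/4}$ is bounded by $|\zeta|^3$, and not merely by $\e^3$. The rest of the solution is therefore controlled by the zero mode, and \eqref{ODE} remains accurate beyond the time $\exp(c/\e^2)$. The terms that break gauge invariance are removed by a normal form in physical space. Pointwise bounds come from testing with wave packets, in the manner of \cite{IT}.

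\subsubsection{Blow-up}
For $N=u^3$ the solution is holomorphic in the amplitude $\nu$, and its Taylor coefficients are holomorphic in the lower half of the $t$-plane. By the maximum principle, existence for real $t$ and all $|\nu|\le\e$ implies existence for imaginary $t$. There \eqref{NLS} is a heat equation with the critical Fujita exponent \cite{Fu,Ha,We}. Complex time goes back to Masuda \cite{Ma}, and it has been used for quadratic equations on bounded domains in \cite{JLT,FS}.

\subsubsection*{Organization of the paper}
Sections \ref{sec:lin} and \ref{sec:est} contain the linear theory and the linear estimates. Section \ref{sec:eq} derives the equation for the vector field. The $L^2$ and $L^\infty$ estimates are proved in Sections \ref{sec:L2} and \ref{sec:Linf}. Theorems \ref{thm:generic}, \ref{thm:stable} and \ref{thm:dich} are proved in Section \ref{sec:boot}, and Theorem \ref{thm:blow} in Section \ref{sec:blow}.

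\subsection*{Notation}
We write $\jx=(1+x^2)^{1/2}$ and $X=x/\sqrt t$. The norms $L^2_x$ and $L^2_X$ are taken at fixed $t$, with respect to $dx$ and $dX$. Constants in $\lesssim$, $\simeq$ and $\mathcal O$ depend on $V$ and $N$ only, unless stated otherwise. We fix $\varrho\in C_c^\infty(-1,1)$ with $\varrho\ge0$ and $\int\varrho=1$.

\section{Linear theory and factorization of the operator}\label{sec:lin}
We use the following standard facts \cite{DT,Ya}. There are generalized eigenfunctions $e(x,k)$, $k\in\R\setminus\{0\}$, with $He=k^2e$ and $|e|\lesssim1$. At each end of the line, $e$ and $\partial_xe$ are asymptotic to $ce^{ikx}+c'e^{-ikx}$ and its derivative, with $|c|,|c'|\le1$. Under (H2) we have $H\ge0$, and $\mathcal Fh(k)=\int\overline{e(x,k)}h\,dx$ is a unitary map onto $L^2(dk/2\pi)$ which diagonalizes $H$.

\subsection{The zero-energy solution}
Since $H\geq0$, Sturm's theorem gives $\varphi>0$. Set $\omega:=\varphi'/\varphi$.

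\begin{lemma}\label{lem:om}
If $V$ is non-generic, then $\varphi\simeq1$, $|\omega|\lesssim\jx^{-5/2}$ and $\jx^{3/2}\omega\in L^1$. If $V$ is generic, the same bounds hold on $x\le1$. On $x\ge1$ we then have $\varphi\simeq x$ and $|\omega|+|1-x\omega|\lesssim1/x$, and moreover $\jx^{1/2}(x\omega)'\in L^1(\R)$.
\end{lemma}
\begin{proof}
We have $|\varphi|\lesssim1+\max(x,0)$ and $\varphi'(x)=\int_{-\infty}^xV\varphi$. With (H1), this gives the bounds on $x\le1$.

The limit $\varphi'(+\infty)\ge0$ vanishes exactly when $V$ is non-generic. In that case $\varphi\to a>0$, and $\varphi'(x)=-\int_x^\infty V\varphi$ gives the bounds on $x\ge1$.

Otherwise $\varphi\simeq x$ on $x\ge1$. The function $\varphi-x\varphi'$ is bounded there, because its derivative $-xV\varphi$ is integrable. Finally, $\omega'=V-\omega^2$ gives $(x\omega)'=\omega(1-x\omega)+xV$.
\end{proof}

\subsection{The partner operator}
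Let $A:=\partial_x-\omega$, with domain $H^1$. Then
\[
H=A^*A,\qquad \tH:=AA^*=-\partial_{xx}+\widetilde V,\qquad\widetilde V=V-2\omega'=2\omega^2-V .
\]
In both cases of Lemma \ref{lem:om},
\begin{equation}\label{Vt}
\int_{|x|\ge R}|\widetilde V|\,dx\lesssim R^{-1},\qquad R\ge1 .
\end{equation}
Neither $\varphi$ nor $1/\varphi$ is in $L^2$, so $A$ and $A^*$ are injective. By polar decomposition, $Ae^{-itH}=e^{-it\tH}A$ on $H^1$, and the map $|k|^{-1}\mathcal FA^*$ extends to a unitary operator which diagonalizes $\tH$. Its kernel is the conjugate of $\tilde e:=|k|^{-1}Ae$.

\begin{lemma}\label{lem:et}
We have $|\tilde e(x,k)|\lesssim1$, uniformly in $x$ and $k$.
\end{lemma}
\begin{proof}
Let $h=Ae$. Then $e'=\omega e+h$ and $h'=-\omega h-k^2e$. The function $E=|h|^2+k^2|e|^2$ therefore satisfies $|E'|\le2|\omega|E$, and $\limsup_{x\to-\infty}E\lesssim k^2$. By Gronwall's inequality, $|h|\lesssim|k|$ on $x\le1$, and on all of $\R$ in the non-generic case.

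Let $V$ be generic and put $x_k=\max(1,|k|^{-1})$. On $[1,x_k]$ we integrate $(\varphi h)'=-k^2\varphi e$ and use $|e|\lesssim1$, which gives $|h|\lesssim|k|+k^2x\lesssim|k|$.

On $[x_k,\infty)$, the logarithmic derivative of $|e'|^2+k^2|e|^2$ is at most $|V|/|k|\le x|V|$ in absolute value. Integrating from $+\infty$ gives $|e'|+|ke|\lesssim|k|$. Since $|\omega|\lesssim|k|$ there, $|h|\lesssim|k|$.
\end{proof}

\section{Linear estimates: smoothing and decay}\label{sec:est}
\subsection{Smoothing estimate}
The following is a finite-time version of the restriction-type inequality in \cite[Section 5]{Po}.

\begin{lemma}\label{lem:smooth}
If $J$ is an interval of length at most $T$, then
\[
\Big\|\int_Je^{it\tH}G(t)\,dt\Big\|_{L^2}\lesssim\|G\|_{\cN}:=\inf_{G=G_1+G_2}\Big(\|G_1\|_{L^1_t(J;L^2_x)}+T^{1/4}\|G_2\|_{L^1_xL^2_t(J)}\Big).
\]
\end{lemma}
\begin{proof}
Only $G_2$ needs attention. By Lemma \ref{lem:et} and Minkowski's inequality, it suffices to show that
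\[
\int_\R\Big|\int_Je^{itk^2}h(t)\,dt\Big|^2dk\lesssim T^{1/2}\|h\|_{L^2(J)}^2 .
\]
For $|k|\le T^{-1/2}$ this is the Cauchy--Schwarz inequality. For $|k|\ge T^{-1/2}$, change variables to $k^2$ and use Plancherel's theorem.
\end{proof}

\subsection{Pointwise bounds}
Define
\[
b(x):=\varphi(x)^{-2}\int_0^x\varphi^2\,dy\quad\text{if $V$ is non-generic},\qquad b(x):=x\quad\text{if $V$ is generic}.
\]
In the first case $b'+2b\omega=1$. Since $b\omega\in L^1$, the function $b-x$ is bounded. For $t\ge1$ and $u=u(t)\in\Sigma$, set
\begin{gather*}
v:=(b+2itA)u,\qquad u=:t^{-1/2}e^{iX^2/4}U,\qquad W:=U/\varphi,\\
\alpha(t):=\|U\|_{L^\infty}=t^{1/2}\|u\|_{L^\infty},\qquad\beta(t):=t^{-1/4}\big(\|v\|_{L^2_x}+\|u\|_{L^2_x}\big).
\end{gather*}
We regard $U$ and $W$ as functions of $(t,X)$. Let $r(t):=|W(t,0)|$ if $V$ is non-generic, and $r:=0$ if $V$ is generic. Finally, put
\[
\cR:=r^3+\alpha^2\beta .
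\]
The identity $(x+2itA)u=2ie^{iX^2/4}\varphi\,\partial_XW$ gives
\begin{equation}\label{basic}
\|\varphi\,\partial_XW\|_{L^2_X}\lesssim\beta,\qquad\|U\|_{L^2_X}\le t^{1/2}\beta .
\end{equation}

\begin{lemma}\label{lem:pt}
We have
\begin{gather}
\alpha\lesssim t^{1/4}\beta,\qquad\|\partial_XU\|_{L^2_X(|X|\ge1)}\lesssim\beta,\label{p1}\\
|U|\lesssim r+\jX^{1/2}\beta,\qquad|U|^3\lesssim\jX^{1/2}\cR,\qquad\big\|\jX^{-1}|U|^3\big\|_{L^2_X}\lesssim\cR.\label{p2}
\end{gather}
If $V$ is generic, then also
\begin{equation}\label{p3}
|U|\lesssim t^{-1/4}\jx^{1/2}\beta,\qquad\|\jx^{-1}U\|_{L^2_x}\lesssim t^{-1/4}\beta .
\end{equation}
\end{lemma}
\begin{proof}
Note that $\partial_XU=\varphi\,\partial_XW+\sqrt t\,\omega U$.

\emph{Non-generic case.} Here $|U|\simeq|W|$, and $\|W\|_{L^\infty}^2\le2\|W\|_{L^2_X}\|\partial_XW\|_{L^2_X}$ gives the bound on $\alpha$. For $|X|\ge1$ we have $\sqrt t|\omega|\lesssim t^{-3/4}|X|^{-5/2}$, and \eqref{p1} follows. By Cauchy--Schwarz and by Hardy's inequality,
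\begin{equation}\label{hardy}
|W-W(t,0)|\lesssim|X|^{1/2}\beta,\qquad\|X^{-1}(W-W(t,0))\|_{L^2_X}\lesssim\beta .
\end{equation}
Together with $|W|^3\lesssim r^3+\alpha^2|W-W(t,0)|$, this proves \eqref{p2}.

\emph{Generic case.} By \eqref{basic}, $\|\varphi\,\partial_xW\|_{L^2_x}\lesssim t^{-1/4}\beta$. Integrate $\partial_xW$ from $+\infty$ and use $\varphi(x)(\int_x^\infty\varphi^{-2})^{1/2}\lesssim\jx^{1/2}$. This gives the first bound in \eqref{p3}. The second follows from Hardy's inequalities
\[
\int_1^\infty|W|^2dx\le4\int_1^\infty x^2|\partial_xW|^2dx,\qquad\int_{-\infty}^1\frac{|W-W|_{x=1}|^2}{(x-1)^2}dx\le4\int_{-\infty}^1|\partial_xW|^2dx .
\]
Since $|\omega|\lesssim\jx^{-1}$, we get $\|\partial_XU\|_{L^2_X(\R)}\lesssim\beta$, and then \eqref{p1}. Since $\jx\le\sqrt t\jX$, \eqref{p3} implies \eqref{p2}.
\end{proof}

\section{The equation for the vector field}\label{sec:eq}
Let $u\in C([0,T_*);\Sigma)$ solve \eqref{NLS}. With $D:=t\partial_t+x\partial_x$, which equals $t\partial_t+\frac X2\partial_X$ in the variables $(t,X)$, we have
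\begin{equation}\label{eqU}
iDU+\partial_X^2U=tVU+\sum_j\lambda_je^{i(j-1)X^2/4}N_j(U).
\end{equation}

\begin{proposition}\label{prop:v}
The function $v$ satisfies, in Duhamel form,
\begin{equation}\label{eqv}
(i\partial_t-\tH)v=\mathcal E+\mathcal O\big(|u|^2(|v|+|u|)\big)+4it\omega N(u)+\sum_{j\ne1}\lambda_j(1-j)\,xN_j(u).
\end{equation}
Here $\mathcal E=2it^{-1}b\omega\,(v-bu)$ if $V$ is non-generic, and $\mathcal E=2(x\omega)'u$ if $V$ is generic.
\end{proposition}
\begin{proof}
Using $\tH A=AH$ and $V-\widetilde V=2\omega'$, we compute
\[
(i\partial_t-\tH)v=2(b'-1)Au+(b'+2b\omega)'u+(b+2itA)N(u).
\]
The first two terms equal $\mathcal E$. This is immediate if $b=x$. Otherwise use $b'+2b\omega=1$ and $2itAu=v-bu$. For $N_j=u^p\bar u^q$, with $p+q=3$ and $p-q=j$,
\[
(b+2itA)N_j=p\,u^{p-1}\bar u^q\,v-q\,u^p\bar u^{q-1}\,\bar v+\big((1-j)b+4it\omega\big)N_j .
\]
Since $b-x$ is bounded, \eqref{eqv} follows.

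To justify the Duhamel formula, treat the two parts of $v$ separately. For $Au$, apply $A$ to the Duhamel formula for $u$. For $bu$, first cut $b$ off at $|x|\simeq n$, so that the product is in $H^1$, and then let $n\to\infty$. The source terms converge in $L^1_t(L^2_x+L^1_x)\subset L^1_tH^{-1}_x$.
\end{proof}

\section{\texorpdfstring{$L^2$}{L2} estimates}\label{sec:L2}
In this section $J=[T,T']$ with $1\le T\le T'\le2T$, and a bar denotes the supremum over $J$. We assume $\bar\alpha\le1$, and we put $Y:=t^{1/4}\beta=\|v\|_{L^2}+\|u\|_{L^2}$. For any function $G(t,X)$,
\begin{equation}\label{scale}
\|t^{-1}G\|_{L^1_t(J;L^2_x)}\lesssim T^{1/4}\sup_J\|G\|_{L^2_X}.
\end{equation}

\subsection{The terms without gauge invariance}
\begin{lemma}\label{lem:NF}
For $j\in\{3,-1,-3\}$ there is a function $\mathcal C_j$ on $J\times\R$ such that
\[
\sup_J\|\mathcal C_j\|_{L^2_x}+\big\|(i\partial_t-\tH)\mathcal C_j-(1-j)xN_j(u)\big\|_{\cN}\lesssim T^{1/4}\bar\cR .
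\]
\end{lemma}
\begin{proof}
\emph{Step 1: Averaging.} For $|X|\ge2$, let
\[
U^\flat(t,X):=\int\varrho(\theta)\,U(t,X+\theta/X)\,d\theta .
\]
For $|\theta|\le1$, the maps $X\mapsto X+\theta/X$ have derivative in $[\frac34,\frac54]$ and take values in $|X|\ge1$. In this step all norms are those of $L^2_X(|X|\ge2)$. By \eqref{p1} and \eqref{p2},
\begin{equation}\label{av1}
|U^\flat|\le\alpha,\qquad\|X(U-U^\flat)\|+\|\partial_XU^\flat\|\lesssim\beta,\qquad\big\|X^{-1}|U^\flat|^3\big\|\lesssim\cR .
\end{equation}
For any $G$ we have $(\partial_XG)(X+\theta/X)=X\partial_\theta[G(X+\theta/X)]$. Integrating by parts in $\theta$, we therefore get
\begin{equation}\label{av2}
|\partial_XU^\flat|\lesssim\alpha|X|,\qquad\|X^{-1}\partial_X^2U^\flat\|+\|X^{-1}(\partial_X^2U)^\flat\|\lesssim\beta .
\end{equation}
Next,
\[
DU^\flat=(DU)^\flat-X^{-1}\int\theta\varrho(\theta)\,(\partial_XU)(t,X+\theta/X)\,d\theta .
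\]
We substitute \eqref{eqU} for $DU$. By (H1) and \eqref{p1}, the potential term obeys
\[
|(tVU)^\flat|\lesssim\alpha\sqrt t\,|X|\int_{|x'|\ge\sqrt t|X|/2}|V|\,dx'\lesssim\alpha t^{-3/4}|X|^{-3/2}\lesssim\beta|X|^{-3/2}.
\]
With \eqref{av2} and \eqref{p2}, we conclude that
\begin{equation}\label{av3}
\|X^{-1}DU^\flat\|\lesssim\beta+\cR .
\end{equation}

\emph{Step 2: The corrector.} Let $\chi(X)$ be smooth, equal to $0$ for $|X|\le2$ and to $1$ for $|X|\ge3$. Define
\[
\mathcal C_j:=e^{ijX^2/4}G,\qquad G:=\frac4j\,\frac{\chi(X)}X\,N_j(U^\flat).
\]
By \eqref{av1}, $\|\mathcal C_j\|_{L^2_x}\lesssim t^{1/4}\cR$. Also $\mathcal C_j$ is bounded in $H^1_x$ on $J$, because $U\in L^2$. A direct computation gives
\[
(i\partial_t+\partial_x^2)\mathcal C_j=\frac{e^{ijX^2/4}}t\Big[\frac{j(1-j)}4X^2G+iDG+i(j-1)X\partial_XG+\frac{ij}2G+\partial_X^2G\Big].
\]
The first term in the bracket is $(1-j)\chi XN_j(U^\flat)$. The others are supported in $|X|\ge2$, where they are bounded by a constant times
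\[
\frac{|U^\flat|^3}{|X|}+\alpha^2|\partial_XU^\flat|+\frac{\alpha^2\big(|DU^\flat|+|\partial_X^2U^\flat|\big)+\alpha|\partial_XU^\flat|^2}{|X|}.
\]
By \eqref{av1}--\eqref{av3}, this is $\mathcal O(\cR)$ in $L^2_X$.

On the other hand, $xN_j(u)=t^{-1}e^{ijX^2/4}XN_j(U)$, and by \eqref{p2} and \eqref{av1},
\[
\|(1-\chi)XN_j(U)\|_{L^2_X}+\|\chi X(N_j(U)-N_j(U^\flat))\|_{L^2_X}\lesssim\cR .
\]
All these errors are acceptable by \eqref{scale}.

It remains to estimate $\widetilde V\mathcal C_j$. By \eqref{p2}, $|\mathcal C_j|\lesssim\cR$, and $\mathcal C_j$ is supported in $|x|\ge\sqrt T$. So \eqref{Vt} gives $\|\widetilde V\mathcal C_j\|_{L^1_xL^2_t}\lesssim T^{-1/2}T^{1/2}\bar\cR$.
\end{proof}

\subsection{The weighted bound}
\begin{proposition}\label{prop:L2}
There is $C$ such that
\[
\bar Y\le Y(T)+C\big(\bar\alpha^2+T^{-1/4}\big)\bar Y+CT^{1/4}\bar r^3 .
\]
\end{proposition}
\begin{proof}
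We have $\|N(u)\|_{L^2}\lesssim t^{-1}\alpha^2\|u\|_{L^2}$, which handles $\|u\|_{L^2}$. For $v$, apply Lemma \ref{lem:smooth} to the equation for $v-\sum_{j\ne1}\lambda_j\mathcal C_j$. By Lemma \ref{lem:NF}, it suffices to bound the first three terms on the right of \eqref{eqv} in $\cN$ by $T^{1/4}\bar\cR+\bar\alpha^2\bar Y+T^{-1/4}\bar Y$. The second of these terms is $\mathcal O(\bar\alpha^2\bar Y)$ in $L^1_tL^2_x$.

\emph{Non-generic case.} Lemma \ref{lem:om} gives $b\omega,\,b^2\omega\in L^2$, and \eqref{p1} gives $\alpha\lesssim Y$. Hence
\[
\|t^{-1}b\omega v\|_{L^1_xL^2_t}\lesssim T^{-1/2}\bar Y,\qquad\|t^{-1}b^2\omega u\|_{L^1_tL^2_x}\lesssim T^{-1/2}\bar\alpha\lesssim T^{-1/2}\bar Y .
\]
By \eqref{p2}, $|t\omega N(u)|\lesssim t^{-1/2}\jx^{1/2}|\omega|\cR$, which is $\mathcal O(\bar\cR)$ in $L^1_xL^2_t$.

\emph{Generic case.} By \eqref{p3}, $|u|\lesssim t^{-1}\jx^{1/2}Y$. So $\|\mathcal E\|_{L^1_xL^2_t}\lesssim T^{-1/2}\bar Y$ by Lemma \ref{lem:om}. Again by \eqref{p3},
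\[
\|t\omega N(u)\|_{L^2_x}\lesssim t^{-1/2}\alpha^2\|\jx^{-1}U\|_{L^2_x}\lesssim t^{-1}\alpha^2Y .\qedhere
\]
\end{proof}

\section{\texorpdfstring{$L^\infty$}{L-infinity} estimates}\label{sec:Linf}
In this section $\alpha\le1$ on the time interval considered.

\subsection{Asymptotics along rays}
For $y\in\R\setminus\{0\}$, put $X_y:=y\sqrt t$ and
\[
\gamma(t,y):=\int\varrho(X-X_y)\,U(t,X)\,dX,\qquad\beta_y(t):=\|\partial_XU\|_{L^2_X(|X-X_y|\le1)}.
\]
If $|X_y|\ge2$, then $|U-\gamma|\lesssim\beta_y\lesssim\beta$ on $|X-X_y|\le1$.

\begin{lemma}\label{lem:ray}
For $t\ge1$ and $|X_y|\ge2$,
\[
it\partial_t\gamma=\lambda_1|\gamma|^2\gamma+E,\qquad|E|\lesssim\beta_y+(\beta+\alpha^3)|X_y|^{-1}.
\]
\end{lemma}
\begin{proof}
We have $t\partial_t\gamma=\int\varrho(X-X_y)\big(DU-\frac12(X-X_y)\partial_XU\big)dX$. We insert \eqref{eqU}. The terms with $\partial_XU$ and $\partial_X^2U$ are $\mathcal O(\beta_y)$, after one integration by parts in the latter. The potential contributes at most
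\[
C\alpha\sqrt t\int_{|x|\ge\sqrt t|X_y|/2}|V|\,dx\lesssim\alpha t^{-3/4}|X_y|^{-5/2}\lesssim\beta|X_y|^{-1}.
\]
In the cubic terms we may replace $U$ by $\gamma$, at a cost $\mathcal O(\beta_y)$. Finally, for $j\ne1$, one integration by parts gives $\int\varrho(X-X_y)e^{i(j-1)X^2/4}dX=\mathcal O(|X_y|^{-1})$.
\end{proof}

\begin{proposition}\label{prop:Linf}
For $t\ge1$,
\[
\alpha(t)\lesssim\alpha(1)+\sup_{[1,t]}\big(r+\beta+\alpha^3\big)+\int_1^t\beta\,\frac{dt'}{t'} .
\]
\end{proposition}
\begin{proof}
For $|X|\le3$, use \eqref{p2}. Otherwise write $X=X_y$. Since $\lambda_1$ is real, Lemma \ref{lem:ray} gives $t\partial_t|\gamma|\le|E|$. Integrate from $t_y:=\max(1,4/y^2)$. At that time $|\gamma|\lesssim\alpha(1)+r(t_y)+\beta(t_y)$, by \eqref{p2}. It remains to note that $\int_{t_y}^\infty|X_y|^{-1}dt/t\le1$.
\end{proof}

\begin{proposition}\label{prop:scat}
If $u$ is global and $\alpha+\beta\lesssim\e$ on $[1,\infty)$, then \eqref{scat} holds.
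\end{proposition}
\begin{proof}
The sets $\Omega_t=\{|y|\ge2t^{-1/2}\}$ increase with $t$. By Fubini's theorem and \eqref{p1}, $\int_{\Omega_t}\beta_y^2\,dy\lesssim t^{-1/2}\beta^2$. Hence
\[
\|E\|_{L^2_y(\Omega_t)}+\|U(t,X_y)-\gamma\|_{L^2_y(\Omega_t)}\lesssim\e t^{-1/4}.
\]
It follows that $|\gamma(t)|$ converges to a function $m$, with $m\lesssim\e$ and $\||\gamma(t)|-m\|_{L^2(\Omega_t)}\lesssim\e t^{-1/4}$. Then $\partial_t(\gamma e^{i\lambda_1m^2\log t})$ is $\mathcal O(\e t^{-5/4})$ in $L^2(\Omega_t)$. So $\gamma e^{i\lambda_1m^2\log t}$ converges, at the rate $\e t^{-1/4}$, to some $w$ with $|w|=m$. The complement of $\Omega_t$ has measure $4t^{-1/2}$, and all functions are $\mathcal O(\e)$ there. The change of variables $x=yt$ gives \eqref{scat}.
\end{proof}

\subsection{Asymptotics of the zero mode}
\begin{proposition}\label{prop:zero}
Let $V$ be non-generic and $\zeta(t):=\zeta[u(t)]$. If $t\ge1$ and $\alpha,\beta\le1$, then
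\[
|\zeta-W(t,0)|\lesssim\beta,\qquad|t\partial_t\zeta-\mu F(\zeta)|\lesssim\beta|\zeta|^2+\beta^2 .
\]
\end{proposition}
\begin{proof}
Since $u\in\Sigma\subset L^1$ and $H\varphi=0$, testing \eqref{NLS} against cut-offs of $\varphi$ gives $i\partial_t\int u\varphi=\int N(u)\varphi$. In the variable $X$,
\[
\int u\varphi\,dx=\int e^{iX^2/4}\varphi^2W\,dX,\qquad t\int N_j(u)\varphi\,dx=\int e^{ijX^2/4}\varphi^4N_j(W)\,dX .
\]
We replace $\varphi$ by $1$ on $X<0$ and by $a$ on $X>0$. The difference is integrable in $x$, since $x\omega\in L^1$. By \eqref{p1}, the errors in the two integrals are $\mathcal O(t^{-1/2}\alpha)=\mathcal O(\beta)$ and $\mathcal O(t^{-1/2}\alpha^3)=\mathcal O(\beta^2)$.

The Fresnel tail $\int_X^\infty e^{ijX'^2/4}dX'$ is $\mathcal O(\jX^{-1})$ for $X\ge0$. So one integration by parts gives, for $G\in L^1\cap H^1$,
\[
\int_{\pm X>0}e^{ijX^2/4}G\,dX=\sqrt\pi e^{i\pi/4}\kappa_j\,G(0)+\mathcal O\Big(\int\jX^{-1}|G'|\,dX\Big),
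\]
where $\kappa_j=j^{-1/2}$ for $j>0$ and $\kappa_j=-i|j|^{-1/2}$ for $j<0$. For $G=W$ the error is $\mathcal O(\beta)$, which proves the first bound. For $G=N_j(W)$, \eqref{hardy} shows that the error is at most
\[
C\beta\,\|\jX^{-1}|W|^2\|_{L^2_X}\lesssim\beta(r^2+\alpha\beta).
\]
Since $F=-i\sum\kappa_j\lambda_jN_j$, we obtain $t\partial_t\zeta=\mu F(W(t,0))+\mathcal O(\beta r^2+\beta^2)$. Now replace $W(t,0)$ by $\zeta$.
\end{proof}

\section{Bootstrap argument}\label{sec:boot}
We now use the time variable $s=\log t$, and a dot denotes $d/ds$. In the generic case we set $\zeta:=0$.

\begin{proposition}\label{prop:boot}
There are $\delta_1,\e_0>0$ with the following property. Let $\|u_0\|_\Sigma\le\e\le\e_0$. Suppose that $u$ exists up to $s=S\ge0$ and that
\[
\mathcal Z:=\sup_{[0,S]}|\zeta|+\int_0^S|\zeta|^3ds\le\delta_1 .
\]
Then, on $[0,S]$,
\begin{gather}
\alpha\lesssim\e+\mathcal Z,\qquad\beta\lesssim\e e^{-s/6}+|\zeta|^3,\label{B1}\\
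\dot\zeta=\mu F(\zeta)+\mathcal O\big(|\zeta|^4+\e^2e^{-s/3}\big).\label{B2}
\end{gather}
In particular, the solution can be continued as long as $\mathcal Z\le\delta_1$.
\end{proposition}
\begin{proof}
Suppose first that $\alpha,\beta\le\delta_0$ on $[0,S]$, for a small constant $\delta_0$. By Proposition \ref{prop:zero} and $r\lesssim\alpha$, we have $r^3\lesssim|\zeta|^3+\alpha^2\beta$. Choose $\delta_0$ small and $T_0$ large. Then Proposition \ref{prop:L2} gives, for $T\ge T_0$,
\[
\bar Y\le2^{1/20}Y(T)+CT^{1/4}\sup_J|\zeta|^3 .
\]
The local theory gives $\alpha+Y\lesssim\e$ for $1\le t\le T_0$. Iterating over dyadic intervals, and using $\frac14-\frac1{20}>\frac16$ to sum, we obtain
\begin{equation}\label{B}
\beta(s)\lesssim B(s):=\e e^{-s/6}+\sup_{0\le\sigma\le s}e^{-(s-\sigma)/6}|\zeta(\sigma)|^3 .
\end{equation}

We next remove the supremum. Note that $B\le B_0:=\e_0+\delta_1^3$, and that $B(\sigma)\le e^{(s-\sigma)/6}B(s)$ for $\sigma\le s$. For $\delta_1$ small, Proposition \ref{prop:zero} therefore gives
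\[
|\dot\zeta(\sigma)|\le\tfrac1{36}|\zeta(\sigma)|+CB(\sigma)^2\le\tfrac1{36}|\zeta(\sigma)|+CB_0^{5/3}e^{(s-\sigma)/18}B(s)^{1/3}.
\]
By Gronwall's inequality, backwards from $s$,
\[
|\zeta(\sigma)|\lesssim e^{(s-\sigma)/18}\big(|\zeta(s)|+B_0^{5/3}B(s)^{1/3}\big).
\]
Cubing and inserting in \eqref{B} gives $B(s)\lesssim\e e^{-s/6}+|\zeta(s)|^3+B_0^5B(s)$. The last term is absorbed, which proves the bound on $\beta$. Then \eqref{B2} follows from Proposition \ref{prop:zero} and $\beta|\zeta|^2\le|\zeta|^4+\beta^2$.

Finally, Proposition \ref{prop:Linf} gives $\sup\alpha\le C'(\e+\mathcal Z)+C\delta_0^2\sup\alpha$, where $C$ does not depend on $T_0$. We may assume $C\delta_0^2\le\frac12$, and \eqref{B1} follows. If $\e_0$ and $\delta_1$ are small, \eqref{B1} implies $\alpha,\beta\le\delta_0/2$. By continuity, the initial assumption holds on all of $[0,S]$.
\end{proof}

By \eqref{B1} and Proposition \ref{prop:scat}, a solution disperses as soon as $\mathcal Z\lesssim\e$ for all $S$. Also, by \eqref{hardy} and Proposition \ref{prop:zero}, in the non-generic case
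\begin{equation}\label{inner}
\sqrt t\,|u(t,x)|=\varphi(x)\big(|\zeta|+\mathcal O(\beta)\big)\qquad\text{for }|x|\le\sqrt t .
\end{equation}

\begin{proof}[Proof of Theorem \ref{thm:generic}]
Here $\mathcal Z=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:stable}]
An asymptotically stable homogeneous vector field has a homogeneous Lyapunov function \cite{Ro}. Taking a suitable power, we get $L\simeq|\zeta|$, homogeneous of degree one and $C^1$ away from $0$, with $\nabla L\cdot F\le-c|\zeta|^3$.

While $\zeta$ is small, \eqref{B2} gives $\frac d{ds}L(\zeta)\le-cL^3+C\e^2e^{-s/3}$ almost everywhere. Hence $L_1:=L(\zeta)+6C\e^2e^{-s/3}$ satisfies $\dot L_1\le-c'L_1^3$, with $L_1(0)\lesssim\e$. It follows that $|\zeta|\lesssim\e(1+\e^2s)^{-1/2}$ and $\mathcal Z\lesssim\e$. These bounds persist for all $s$ by continuity. The improved decay follows from \eqref{inner}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:dich}]
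\emph{Step 1: Times $s\lesssim\e^{-2}$.} Let $Z$ solve \eqref{ODE} with $Z(0)=\zeta[u_0]$, and fix $0<\tau_1<\tau_*$. By the local theory, $\zeta|_{s=0}=\e\zeta[u_0]+\mathcal O(\e^3)$. By \eqref{B2}, the function $z(\tau):=\e^{-1}\zeta|_{s=\tau/\e^2}$ solves \eqref{ODE} up to an error
\[
\mathcal O\big(\e|z|^4+\e^{-1}e^{-\tau/(3\e^2)}\big).
\]
The second term has integral $\mathcal O(\e)$. By Gronwall's inequality and continuity, the solution exists up to $s_1:=\tau_1/\e^2$, and
\begin{equation}\label{shadow}
z=Z+\mathcal O(\e)\ \text{ on }[0,\tau_1],\qquad\mathcal Z=\mathcal O(\e)\ \text{ for }S=s_1 .
\end{equation}
The constants depend on $\tau_1$, $\sup_{[0,\tau_1]}|Z|$ and $\|u_0\|_\Sigma$.

\emph{Step 2: An invariant cone.} In case (a) of Definition \ref{def}, let $\Gamma=\C\setminus\{0\}$ and $L=\rho e^{h(\theta)}$, where
\[
gh'=\bar f-f,\qquad\bar f:=\iota\Big/\int_0^{2\pi}|g|^{-1}d\theta .
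\]
The function $h$ is periodic, and $\nabla L\cdot F=\bar f\rho^2L$. In case (b), let $L=\rho$, and let $\Gamma$ be a narrow sector around $\theta_*$ on which $f\neq0$ and on whose sides $g$ points strictly inwards.

In both cases $(\operatorname{sgn}\iota)\nabla L\cdot F\simeq L^3$ on $\Gamma$, and $Z(\tau)$ is in the interior of $\Gamma$ for $\tau$ close to $\tau_*$. So $\tau_*=\infty$ if $\iota<0$. If $\iota>0$, then $\tau_*<\infty$ and $|Z(\tau)|\to\infty$ as $\tau\to\tau_*$. We take $\tau_1$ close to $\tau_*$, so that $\zeta(s_1)\in\Gamma$ for small $\e$, by \eqref{shadow}.

\emph{Step 3: Later times.} Let $\delta_2\ll\delta_1$ depend only on $V$ and $N$. This is possible because only finitely many cones occur. For $s\ge s_1$, and as long as
\begin{equation}\label{window}
e^{-s/12}\le|\zeta|\le\delta_2,\qquad\mathcal Z\le\delta_1,
\end{equation}
the error in \eqref{B2} is $\mathcal O(|\zeta|^4)$. So $\zeta$ stays in $\Gamma$, and $(\operatorname{sgn}\iota)\dot L\simeq L^3$. Therefore
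\begin{equation}\label{mono}
(\operatorname{sgn}\iota)\big(L(s_1)^{-2}-L(s)^{-2}\big)\simeq s-s_1,\qquad\int_{s_1}^s|\zeta|^3d\sigma\lesssim|L(s)-L(s_1)| .
\end{equation}

If $\iota<0$, then \eqref{shadow} and \eqref{mono} give $|\zeta|\simeq\e(1+\e^2s)^{-1/2}$ and $\mathcal Z\lesssim\e$. So \eqref{window} holds for all $s\ge s_1$, and (i) follows from \eqref{B1} and \eqref{inner}.

If $\iota>0$, then $L$ increases, and $\mathcal Z\le\mathcal O(\e)+C\delta_2<\delta_1$. So \eqref{window} holds until the first time $s_\e$ at which $|\zeta|=\delta_2$. By \eqref{mono},
\[
0\le\e^2s_\e-\tau_1\lesssim|z(\tau_1)|^{-2}.
\]
Let $\e\to0$ and then $\tau_1\to\tau_*$. This gives $\e^2s_\e\to\tau_*$. At $T_\e=e^{s_\e}$ we have $\beta\lesssim\e+\delta_2^3$, and \eqref{inner} gives (ii).
\end{proof}

\section{Blow-up and concluding remarks}\label{sec:blow}
In the next two subsections $V$ is non-generic, $N=u^3$, and $0\le u_0\in\Sigma$. We put $I_0:=\int u_0\varphi>0$. The letter $s$ now denotes the time in the heat equation
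\begin{equation}\label{heat}
\partial_sw=-Hw+w^3,\qquad w(0)=\e u_0 .
\end{equation}

\subsection{From real to imaginary time}
\begin{lemma}\label{lem:transfer}
There is $C$, depending on $V$ and $u_0$, with the following property. Let $\e_1\le1$, let $T$ be large, and suppose that $T(\nu)>T$ for all $|\nu|\le\e_1$. Then, for $0<\e<\e_1(1-C/\log T)$, equation \eqref{heat} has a nonnegative solution in $C([0,T/\log^2T];H^1)$.
\end{lemma}
\begin{proof}
The operators $e^{-itH}$ are uniformly bounded on $H^1$ for $\operatorname{Im}t\le0$, and they are holomorphic in $\operatorname{Im}t<0$. Define $u_1(t)=e^{-itH}u_0$ and, for $n\geq2$,
\[
u_n(t)=-i\int_0^te^{-i(t-t')H}\sum_{n_1+n_2+n_3=n}(u_{n_1}u_{n_2}u_{n_3})(t')\,dt',
\]
where the integral is along the segment $[0,t]$. These $H^1$-valued functions are continuous on $\operatorname{Im}t\le0$ and holomorphic in the interior. For real $t$ they are the Taylor coefficients in $\nu$ of the solution with data $\nu u_0$, and $u_n(-t)=\overline{u_n(t)}$. Comparison with the Taylor coefficients of the solution of $y'=Cy^3$, $y(0)=C\nu$, gives
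\begin{equation}\label{crude}
\|u_n(t)\|_{H^1}\le(C\jt^{1/2})^n,\qquad\operatorname{Im}t\le0 .
\end{equation}

The nonlinearity is holomorphic. So, by the local theory and the hypothesis, $\nu\mapsto u\in C([0,T];H^1)$ is holomorphic near the closed disc $|\nu|\le\e_1$. Cauchy's inequalities give $K\ge1$, independent of $n$, such that $\|u_n(t)\|_{H^1}\le K\e_1^{-n}$ for real $|t|\le T$.

The function $\log\|u_n(t)\|_{H^1}$ is subharmonic in the lower half-disc of radius $T$. Seen from the point $-is$, the arc has harmonic measure $\frac4\pi\arctan(s/T)\le2s/T$. Using \eqref{crude} on the arc, we get for $0\le s\le T/\log^2T$
\[
\|u_n(-is)\|_{H^1}\le K\e_1^{-n}(CT^{1/2})^{2ns/T}\le K\e_1^{-n}(1+C/\log T)^n .
\]
Thus $w(s):=-i\sum_n(i\e)^nu_n(-is)$ converges uniformly in $H^1$. This is the Picard series of \eqref{heat}. Its terms are nonnegative, since $e^{-sH}$ preserves positivity.
\end{proof}

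\subsection{The lifespan of the heat equation}
The next lemma is a quantitative form of the critical Fujita argument \cite{Ha,We}.

\begin{lemma}\label{lem:heat}
If \eqref{heat} has a nonnegative solution on $[0,S]$, then $\e^2\log S\le\tau_0+o(1)$ as $\e\to0$.
\end{lemma}
\begin{proof}
The function $h=w/\varphi$ solves $\partial_sh=\varphi^{-2}\partial_x(\varphi^2\partial_xh)+\varphi^2h^3$. Let $p(s,x,y)$ be the kernel of the linear part with respect to $\varphi^2dy$. It is a probability density.

\emph{Step 1: The kernel.} In the coordinate $\int_0^x\varphi^2$, the linear part is a uniformly elliptic operator in divergence form. The Gaussian bounds and H\"older estimates of \cite{Na,Ar} therefore apply, uniformly in $\Lambda$, to the kernels $\Lambda p(\Lambda^2s,\Lambda x,\Lambda y)$. These correspond to the weights $\varphi^2(\Lambda\,\cdot)$, which tend to $\mathbf 1_{x<0}+a^2\mathbf 1_{x>0}$ as $\Lambda\to\infty$. By compactness and uniqueness, the kernels converge, locally uniformly on $s>0$, to the kernel of the limiting weight. The latter is continuous, and at $y=0$ it equals
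\[
q(s,x):=\frac{e^{-x^2/4s}}{\sqrt{\pi s}\,(1+a^2)} .
\]
Indeed, $q$ solves the heat equation, has zero flux at $x=0$, and has mass one.

Consequently, given $\delta\in(0,\frac12)$ and $K\ge1$, there are $\ell\ge2$ and $s_0\ge\ell$ such that
\begin{equation}\label{kernel}
p(s-\sigma,x,y)\ge(1-\delta)\,q(s,x)
\end{equation}
whenever $s\ge s_0$, $0\le\sigma\le s/\ell$, $|x|\le K\sqrt s$ and $|y|\le K\sqrt{s/\ell}$.

\emph{Step 2: A differential inequality.} For $s\ge1$ put
\[
m(s):=\e\int_{|y|\le K}u_0\varphi\,dy+\int_1^s\int_{|y|\le K\sqrt\sigma}h^3\varphi^4\,dy\,d\sigma .
\]
By Duhamel's formula and \eqref{kernel}, $h(s,x)\ge(1-\delta)q(s,x)\,m(s/\ell)$ for $s\ge s_0$ and $|x|\le K\sqrt s$. Moreover,
\[
\lim_{s\to\infty}s\int q^3\varphi^4dx=c_*:=\frac{1+a^4}{\sqrt3\,\pi(1+a^2)^3},\qquad\tau_0=\frac1{2c_*I_0^2}.
\]
Choose $K$, and then $s_0$, large depending on $\delta$. We obtain
\begin{equation}\label{delay}
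m(1)\ge(1-\delta)\e I_0,\qquad s\,m'(s)\ge(1-\delta)^4c_*\,m(s/\ell)^3\quad\text{for }s_0\le s\le S .
\end{equation}

\emph{Step 3: An upper bound.} We may assume $S\ge s_0$. Let $G(\sigma)=\int p(S-\sigma,0,y)h(\sigma,y)\varphi^2dy$. By Jensen's inequality, $G'\ge cG^3$ on $(0,S)$, and so $G(S/2)\le(cS)^{-1/2}$. By Duhamel's formula and \eqref{kernel}, $G(S/2)\ge(1-\delta)q(S,0)\,m(S/\ell)$. Hence $m(S/\ell)\le C$.

\emph{Step 4: Conclusion.} The function $m$ is nondecreasing. By \eqref{delay}, for $s\geq s_0$ it passes from a level $\xi$ to the level $(1+\delta)\xi$ while $\log s$ increases by at most
\[
\log\ell+\frac{\delta}{(1-\delta)^4c_*\xi^2}.
\]
We sum over the levels $\xi=(1+\delta)^n(1-\delta)\e I_0$ below $C$. There are $\mathcal O_\delta(\log\frac1\e)$ of them. This gives
\[
\log S\le\mathcal O_\delta\big(\log\tfrac1\e\big)+\frac{(1+\delta)^2}{(2+\delta)(1-\delta)^6c_*I_0^2\,\e^2}.
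\]
Since $\delta$ is arbitrary, the lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:blow}]
Let $\tau>\tau_0$ and $T=\exp(\tau/\e^2)$. Suppose that $T(\nu)>T$ for all $|\nu|\le\e$. Lemma \ref{lem:transfer} gives a solution of \eqref{heat}, with amplitude $(1-o(1))\e$, on an interval $[0,S]$ with $\e^2\log S\to\tau$. For small $\e$ this contradicts Lemma \ref{lem:heat}. So the upper limit in \eqref{life} is at most $\tau_0$.

For the lower bound, \eqref{ODE} gives $Z(\tau)^{-2}=Z(0)^{-2}+2i\mu\tau/\sqrt3$. Hence the solutions with $|Z(0)|\le|\zeta[u_0]|$ are uniformly bounded on $[0,\tau_1]$, for every
\[
\tau_1<\frac{\sqrt3}{2\mu|\zeta[u_0]|^2}=\tau_0 .
\]
Step 1 of the proof of Theorem \ref{thm:dich} applies uniformly to the data $\e\cdot(\nu/\e)u_0$ with $|\nu|\le\e$. It gives $\log T(\nu)\ge\tau_1/\e^2$ for small $\e$. The last assertion of the theorem follows from \eqref{life} and Theorem \ref{thm:generic}.
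\end{proof}

\subsection{Concluding remarks}
The proof of Lemma \ref{lem:transfer} is not specific to one dimension. Consider $i\partial_tu=-\Delta u+u^2$ on $\R^2$, the other critical case with an integer power. Work in the algebra $H^2(\R^2)$, replace \eqref{crude} by $(C\jt)^n$, and set $w(s)=-\sum(-\e)^nu_n(-is)$. If the Schr\"odinger solutions with data $\nu u_0$ were global for all $|\nu|\le2\e$, then $\partial_sw=\Delta w+w^2$, $w(0)=\e u_0$, would have a global solution. For $u_0\ge0$, $u_0\ne0$, this is impossible by Hayakawa's theorem \cite{Ha}. So this equation also has arbitrarily small Schwartz data that blow up in finite time.

We finish with what is not proved here. For non-generic $V$, our theorems leave out the orbits of \eqref{ODE} that tend neither to zero nor to infinity. This includes $N=\pm|u|^2u$, the equation of \cite{Po}, for which \eqref{ODE} is a rotation and the error term in \eqref{B2} matters. They also leave out the repelling rays, except in Theorems \ref{thm:stable} and \ref{thm:blow}. Finally, Theorem \ref{thm:dich}(ii) stops at $T_\e$, when the solution leaves the perturbative regime. Its later behavior is not determined here, even for the defocusing equation of Corollary \ref{cor:ham}.

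\end{document}
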